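# Rapid mixing of the switch chain by a maximum principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amanatidis and Kleer proved that the switch chain mixes rapidly for strongly stable degree sequences, and for joint degree matrices with two classes. We give a short elementary proof of both theorems, which needs neither stability nor a bound on the number of classes. For degree sequences it gives the optimal worst-case spectral gap of the switch graph. The proof uses no flows, auxiliary states or harmonic analysis. Its main tool is to look at the largest increment of an eigenfunction.

## 1. Results and background

Let $\Omega$ be the set of simple graphs on $V=\{1,\dots,n\}$ with a given degree sequence $d$. Let $m$ be their number of edges, and assume $|\Omega|\ge2$. A *switch* replaces two disjoint edges $ik,jl$ by two non-edges $il,jk$. The *switch graph* has vertex set $\Omega$ and joins graphs that differ by a switch. Its Laplacian is
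$$\Delta f(G)=\sum_{G'\sim G}\bigl(f(G)-f(G')\bigr).$$

The *switch chain* of [1] stays put with probability $1/2$. Otherwise it picks two random edges and a random perfect matching of their four endpoints, and performs the corresponding switch if there is one. Every switch has the same probability $\theta\ge 1/(3m^2)$, so the transition matrix is $I-\theta\Delta$.

**Theorem 1.** *For every degree sequence, the second smallest eigenvalue of $\Delta$ is at least $2$. Consequently, for $0<\varepsilon<1$,*
$$t_{\rm mix}(\varepsilon)\le\bigl\lceil \tfrac32m^2\ln(|\Omega|/\varepsilon)\bigr\rceil .$$
*In particular, $t_{\rm mix}(\varepsilon)\le n^6\ln(1/\varepsilon)$ for $\varepsilon\le1/2$.*

The constant $2$ is attained by $d=(2,2,1,1)$, whose switch graph is a single edge.

The main theorem of [1] is the bound $t_{\rm mix}(\varepsilon)\le q(n)^k\ln(1/\varepsilon)$, with $q$ a polynomial, for families that are strongly stable with constant $k\ge1$. Theorem 1 gives this with $q(n)=n^6$. (A bound of this form must be read with $\varepsilon$ bounded away from $1$, since $t_{\rm mix}(\varepsilon)\ge1$ whenever $\varepsilon<1-1/|\Omega|$.)

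Now partition $V$ into classes $V_\alpha$, on each of which $d$ is constant. Let $\Omega_c\subseteq\Omega$ consist of the graphs with exactly $c_{\alpha\beta}$ edges between $V_\alpha$ and $V_\beta$, for all $\alpha,\beta$. The matrix $c$ is the *joint degree matrix*. The *restricted switch chain* rejects switches that leave $\Omega_c$. Assume $|\Omega_c|\ge2$.

**Theorem 2.** *For every joint degree matrix, the Laplacian of the switch graph induced on $\Omega_c$ has second smallest eigenvalue at least $1/3$. Consequently, the restricted chain satisfies $t_{\rm mix}(\varepsilon)\le\lceil 9m^2\ln(|\Omega_c|/\varepsilon)\rceil$.*

The second theorem of [1] is rapid mixing in the case of two classes.

### Previous results

Kannan, Tetali and Vempala [11] began the study of the mixing time. Cooper, Dyer and Greenhill [4] proved rapid mixing for regular graphs. Amanatidis and Kleer [1] build a multicommodity flow for an auxiliary chain on graphs with perturbed degrees, using pairings, circuit decompositions and encodings. They then contract and reroute this flow, using a theorem on switch distances. Flow arguments also cover $P$-stable sequences [7]; see also [10]. Robertson [14] obtains the much sharper bound $O(d_{\max}^2m\log m)$ when $m\ge Cd_{\max}^8$. For joint degree matrices with more than two classes, rapid mixing was known for a related chain on the balanced realizations [8].

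In 2026, Fu, Qin and Wang [9] settled all *bipartite* degree sequences. They resample two rows of a matrix at a time and apply a squaring argument of Caputo [2]. Resamplings of disjoint row pairs commute, so the problem reduces to an inequality for three rows. That inequality is the hard part of their paper, and they prove it by harmonic analysis on Johnson schemes.

OpenAI [13] has since announced polynomial mixing for all undirected degree sequences. I did not have access to that manuscript while writing, so I cannot compare the proofs line by line. To my recollection it also squares a sum of vertex-pair projections and treats triples and disjoint pairs separately. I claim no priority for that outline, or for polynomial mixing without stability.

### What is new

1. **A short proof of the three-row inequality.** Step 1 of Lemma 3 is one paragraph and replaces all the harmonic analysis in [9]. Step 2 is essentially their argument for functions of the counts.
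2. **An elementary treatment of disjoint pairs.** In undirected graphs these resamplings do not commute. We control them by an exact identity and an inequality for random subsets (Lemmas 5 and 6). This yields the sharp constant $2$.
3. **Any number of degree classes.** To my knowledge, Theorem 2 is new for three or more classes.

Bounding an eigenvalue through the largest increment of its eigenfunction is a classical device, associated with M.-F. Chen (see [12, Theorem 13.1]). Resampling a vertex pair is the undirected Curveball move [3].

Sections 2–6 prove Theorem 1. The only result on Markov chains they quote is the standard bound $t_{\rm mix}(\varepsilon)\le\lceil\gamma^{-1}\ln(|\Omega|/\varepsilon)\rceil$ for a lazy symmetric chain with spectral gap $\gamma$ [12, Chapter 12].

## 2. Resampling a pair of vertices

Probabilities, inner products and norms refer to the uniform distribution. A *pair* is a two-element set.

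For disjoint pairs $a,b\subseteq V$, let $M_{ab}$ be the event that the edges between $a$ and $b$ form a perfect matching. On $M_{ab}$, let $\sigma_{ab}$ replace this matching by the other perfect matching between $a$ and $b$. Off $M_{ab}$, let $\sigma_{ab}$ do nothing. This is an involution of $\Omega$, and each switch arises from exactly one $\{a,b\}$.

Let $G-a$ be the graph induced on $V\setminus a$, and define
$$E_af=\mathbb E[f\mid G-a],\qquad h_a=I-E_a,\qquad H=\sum_a h_a .$$
Each $h_a$ is an orthogonal projection, so $\langle f,Hf\rangle=\sum_a\|h_af\|^2$.

An *$a$-fibre* is the set of all graphs in $\Omega$ with a given $G-a$. Let $a=\{i,j\}$. On a fibre, the degrees determine how many neighbours each other vertex has in $a$, and hence whether $ij$ is an edge. Let $S$ be the set of vertices outside $a$ with exactly one neighbour in $a$. The only freedom is the set $X\subseteq S$ of those joined to $i$, and the only constraint is on its size $r$. So **a fibre is the family of all $r$-subsets of $S$.**

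We will show that $H^2\ge2H$ by expanding over ordered $(a,b)$:
$$\|Hf\|^2=\langle f,Hf\rangle+\sum_{|a\cap b|=1}\langle h_af,h_bf\rangle+\sum_{a\cap b=\emptyset}\langle h_af,h_bf\rangle. \tag{1}$$
Section 3 shows that the first sum is nonnegative. Sections 4 and 5 show that the second is at least $\langle f,Hf\rangle$.

## 3. Overlapping pairs

**Lemma 3** (the three-row inequality of [9]). *Consider a uniformly random $0/1$ matrix with three rows $R_1,R_2,R_3$ and prescribed row and column sums. Let $P_i=\mathbb E[\,\cdot\mid R_i]$. If $(P_1+P_2+P_3)f=\lambda f$ with $\lambda>2$, then $f$ is constant.*

*Proof.* Put $g_i=P_if$, a function of $R_i$. Since $\lambda f=g_1+g_2+g_3$, it suffices to show that each $g_i$ is constant. Applying $P_1$ gives
$$(\lambda-1)\,g_1(R_1)=\mathbb E\bigl[g_2(R_2)+g_3(R_3)\mid R_1\bigr], \tag{2}$$
and similarly for the other rows.

*Step 1: exchanging columns of equal sum.* A transposition $\tau$ of two columns with equal sums preserves the distribution. Let $\delta$ be the maximum of $|g_i(R)-g_i(\tau R)|$ over all such $\tau$, all $i$, and all possible values $R$ of $R_i$. Suppose that $\delta>0$, attained at $\tau$, $R$ and, say, $i=1$. Then $\tau R\ne R$. Two distinct $0/1$ columns of height three with equal sums differ in exactly two rows. So whenever $R_1=R$, the transposition changes *exactly one* of $R_2,R_3$. By (2),
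$$(\lambda-1)\delta=\Bigl|\,\mathbb E\Bigl[\sum_{j=2,3}\bigl(g_j(R_j)-g_j(\tau R_j)\bigr)\Bigm| R_1=R\Bigr]\Bigr|\le\delta .$$
This contradicts $\lambda>2$, so $\delta=0$.

*Step 2: changing the counts.* Columns of sum $0$ or $3$ are fixed. Let $x_i$ count the ones of row $i$ in columns of sum $1$, and let $y_i$ count its zeros in columns of sum $2$. The row sum fixes $y_i-x_i$. By Step 1, $g_i$ is therefore a function of $x_i$ alone, and (2) gives
$$(\lambda-1)\,g_1(t)=\mathbb E\bigl[g_2(x_2)+g_3(x_3)\mid x_1=t\bigr]. \tag{3}$$
The number of matrices with given counts is a product of two multinomial coefficients. Hence
$$\mathbb P(x_1,x_2,x_3)\ \propto\ \prod_{i=1}^3\frac1{x_i!\,y_i!} \tag{4}$$
on the integer vectors with the prescribed sum $x_1+x_2+x_3$ and all $x_i,y_i\ge0$. In particular, each $x_i$ ranges over an interval of integers.

Now let $\delta$ be the maximum of $|g_i(t+1)-g_i(t)|$ over all $i$ and consecutive values $t,t+1$ of $x_i$. Suppose that $\delta>0$, attained at $t$ and, say, $i=1$. Let $(x_2,x_3)$ have the conditional law given $x_1=t$, and let $(x_2',x_3')$ have the conditional law given $x_1=t+1$.

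By (4), the law of $x_2'$ is the law of $x_2$ reweighted by the factor $x_3y_3$. This factor is a nonincreasing function of $x_2$, so we can couple the two variables with $x_2'\le x_2$. Thus
$$|\mathbb E g_2(x_2)-\mathbb E g_2(x_2')|\le\delta\,(\mathbb Ex_2-\mathbb Ex_2').$$
The same holds for row $3$. The two right-hand sides add up to $\delta$, because $x_2+x_3=x_2'+x_3'+1$. So (3) gives $(\lambda-1)\delta\le\delta$, again a contradiction. Hence each $g_i$ is constant. ∎

**Corollary 4.** *For every three-element set $T\subseteq V$ and every $f:\Omega\to\mathbb R$,*
$$\sum_{a,b\subset T,\ a\ne b}\langle h_af,h_bf\rangle\ge0 .$$

*Proof.* Say $T=\{1,2,3\}$, and condition on $G-T$. This fixes the number of neighbours in $T$ of each outside vertex, and hence the number $e$ of edges inside $T$.

Take the adjacency matrix between $T$ and $V\setminus T$. Append one column, whose $i$th entry is $1$ exactly when $T\setminus\{i\}$ is a non-edge. This column has sum $3-e$, and row $i$ now has sum $d_i-e+1$. We obtain a bijection between the conditioned graphs and all three-row $0/1$ matrices with these row and column sums.

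The appended entry of a row is determined by its other entries, so $E_{T\setminus\{i\}}$ becomes $P_i$. By Lemma 3, the operator $H_T=\sum_{a\subset T}h_a=3I-\sum_iP_i$ has its eigenvalues in $\{0\}\cup[1,3]$. Hence $\|H_Tf\|^2\ge\langle f,H_Tf\rangle$. Expand this inequality and average over $G-T$. ∎

## 4. Inside one fibre

Let $X$ be a uniformly random $r$-subset of an $s$-element set $S$, where $0<r<s$. For a pair $b\subseteq S$, let $\tau_b$ transpose its two elements, and let $\chi_b$ be the indicator of $|X\cap b|=1$.

**Lemma 5.** *If $\mathbb E\varphi(X)=0$, then*
$$\|\varphi\|^2+\sum_b\mathbb P(\chi_b=1)\,\mathbb E[\varphi\mid\chi_b=1]^2\ \le\ \frac14\sum_b\|\varphi-\varphi\circ\tau_b\|^2 .$$

*Proof.* Define the self-adjoint operators
$$Lg=\sum_b(g-g\circ\tau_b),\qquad Kg=\sum_b\mathbb E[g\mid\chi_b=1]\,\chi_b .$$
Constants are eigenfunctions of both, since $\sum_b\chi_b=r(s-r)$. The claim reads $\|\varphi\|^2+\langle\varphi,K\varphi\rangle\le\frac12\langle\varphi,L\varphi\rangle$. It suffices to show that, on functions of mean zero,
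$$L\ge s\qquad\text{and}\qquad K\le\tfrac12(s-2).$$
(The first bound is the well-known Bernoulli–Laplace gap [6].)

Call two $r$-sets *adjacent* if they differ by one exchange. Let $g$ be a nonconstant eigenfunction of $L$ or $K$, with eigenvalue $\mu$. Choose adjacent sets $Y=C\cup\{k\}$ and $Z=C\cup\{l\}$ that maximize $\delta=g(Y)-g(Z)$. Then $\delta>0$.

*The operator $L$.* Every set has $N=r(s-r)$ neighbours, so
$$\mu\delta=N\delta-\Bigl(\sum_{Y'\sim Y}g(Y')-\sum_{Z'\sim Z}g(Z')\Bigr).$$
In the bracket, the $s-2$ common neighbours cancel. The terms $Y'=Z$ and $Z'=Y$ together contribute $-\delta$. The transposition $\tau_{kl}$ matches the other $N-s+1$ neighbours of $Y$ with the other neighbours of $Z$. Matched sets are adjacent, so each match contributes at most $\delta$. Hence $\mu\ge s$.

*The operator $K$.* Put $w_b=\mathbb E[g\mid\chi_b=1]$. Only pairs containing exactly one of $k,l$ have $\chi_b(Y)\neq\chi_b(Z)$, so
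$$\mu\delta=\sum_{z\in S\setminus\{k,l\}}\pm(w_{kz}-w_{lz}).$$
Moreover,
$$|w_{kz}-w_{lz}|=\bigl|\mathbb E[g-g\circ\tau_{kl}\mid\chi_{kz}=1]\bigr|\le\delta\,\mathbb P(\chi_{kl}=1\mid\chi_{kz}=1)=\delta/2 .$$
The last equality holds because $\tau_{kz}$ preserves the event $\chi_{kz}=1$ and flips $\chi_{kl}$ on it. Hence $\mu\le(s-2)/2$. ∎

We translate this back to graphs. For $f:\Omega\to\mathbb R$ and disjoint pairs $a,b$, put
$$D_{ab}=\tfrac14\|f-f\circ\sigma_{ab}\|^2,\qquad Q_{ab}=\sum_F\mathbb P(F\cap M_{ab})\,\mathbb E[h_af\mid F\cap M_{ab}]^2,$$
where $F$ ranges over the $a$-fibres that meet $M_{ab}$.

Fix an $a$-fibre, with its set $S$. If $b\subseteq S$, then $M_{ab}$ is the event $\chi_b=1$ and $\sigma_{ab}$ acts as $\tau_b$. Otherwise $M_{ab}$ misses the fibre and $\sigma_{ab}$ acts trivially. On the fibre, $\varphi=h_af$ has mean zero and differs from $f$ by a constant. Apply Lemma 5 and average over the fibres; one-point fibres contribute zero to every term. We get, for every pair $a$,
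$$\|h_af\|^2+\sum_{b:\,b\cap a=\emptyset}Q_{ab}\ \le\sum_{b:\,b\cap a=\emptyset}D_{ab}. \tag{5}$$

## 5. Disjoint pairs

**Lemma 6.** *For disjoint pairs $a,b$,*
$$\langle h_af,h_bf\rangle\ge D_{ab}-\tfrac12(Q_{ab}+Q_{ba}).$$

*Proof.* Write $U=V\setminus(a\cup b)$, $M=M_{ab}$ and $\sigma=\sigma_{ab}$. Partition $\Omega$ into *cells* by fixing:

- the graphs induced on $U$, on $a$ and on $b$;
- for each vertex of $U$, its number of neighbours in $a$ and its number of neighbours in $b$.

These data are determined by $G-a$, and also by $G-b$. So each cell is a union of $a$-fibres and a union of $b$-fibres. We work inside one cell.

Let $A$ be the set of edges between $a$ and $U$, and let $B$ be the set of edges between $b$ and $U$. In the cell,
$$E_a=\mathbb E[\,\cdot\mid B],\qquad E_b=\mathbb E[\,\cdot\mid A].$$
Write $f=f_0+f_1(A)+f_2(B)$, where $f_0$ is orthogonal to all functions of $A$ and to all functions of $B$. Put
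$$u=f_1-\mathbb E[f_1\mid B],\qquad v=f_2-\mathbb E[f_2\mid A].$$
Then $h_af=f_0+u$ and $h_bf=f_0+v$, and $f_0$ is orthogonal to $u$ and $v$. We claim that
$$\mathbb E[uv]=\mathbb P(M)\,\mathbb E[h_af\mid M]\,\mathbb E[h_bf\mid M], \tag{6}$$
where the right side is $0$ if $M$ is empty.

Given $A$ and $B$, it remains to choose the $2\times2$ adjacency matrix between $a$ and $b$. Its number $e$ of ones is constant on the cell. Its row sums are determined by $A$, and its column sums by $B$. For any value of $A$ and any value of $B$ that occur in the cell, the graphs having both values correspond to the $0/1$ matrices with these sums.

*Case $e\ne2$.* There is always exactly one such matrix, so $A$ and $B$ are independent. Then $u=f_1-\mathbb Ef_1$ and $v=f_2-\mathbb Ef_2$, so $\mathbb E[uv]=0$. Also $M$ is empty, so (6) holds.

*Case $e=2$.* Let $\alpha(A)$ indicate that the row sums are $(1,1)$, and let $\beta(B)$ indicate that the column sums are $(1,1)$. The number of matrices is $2$ if both hold, $1$ if exactly one holds, and $0$ otherwise. That is,
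$$\mathbb P(A,B)\propto\alpha(A)+\beta(B).$$
So $\mathbb E[f_1\mid B]$ depends only on $\beta$, and $\mathbb E[f_2\mid A]$ depends only on $\alpha$.

The cell is the disjoint union of the events $M=\{\alpha=\beta=1\}$, $\{\beta=0\}$ and $\{\alpha=0\}$. On each of them, $\alpha$ and $\beta$ are constant and $(A,B)$ is uniform on a product set. Hence, on each of them, $u$ is a function of $A$, $v$ is a function of $B$, and the two are independent.

Since $\mathbb E[u\mid B]=0$, the function $u$ has mean zero on $\{\beta=0\}$. Likewise $v$ has mean zero on $\{\alpha=0\}$. Therefore $\mathbb E[uv]=\mathbb P(M)\,\mathbb E[u\mid M]\,\mathbb E[v\mid M]$. Finally, $f_0$ is orthogonal to $\mathbf 1_M=\alpha+\beta-1$, so it has mean zero on $M$. This proves (6).

We now bound the two terms of
$$\mathbb E[h_af\cdot h_bf]=\mathbb E[f_0^2]+\mathbb E[uv].$$
Since $\sigma$ preserves $A$ and $B$,
$$\tfrac14\mathbb E[(f-f\circ\sigma)^2]=\tfrac14\mathbb E[(f_0-f_0\circ\sigma)^2]\le\mathbb E[f_0^2].$$
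By (6),
$$\mathbb E[uv]\ge-\tfrac12\,\mathbb P(M)\bigl(\mathbb E[h_af\mid M]^2+\mathbb E[h_bf\mid M]^2\bigr).$$
By Jensen's inequality,
$$\mathbb P(M)\,\mathbb E[h_af\mid M]^2\le\sum_F\mathbb P(F\cap M)\,\mathbb E[h_af\mid F\cap M]^2,$$
summed over the $a$-fibres of the cell that meet $M$. The same holds for $b$. Averaging over the cells gives the lemma. ∎

## 6. Proof of Theorem 1

Two distinct overlapping pairs lie in exactly one triple. So the first sum in (1) is nonnegative by Corollary 4. By Lemma 6 and (5), the second sum is at least
$$\sum_{a\cap b=\emptyset}(D_{ab}-Q_{ab})\ge\sum_a\|h_af\|^2=\langle f,Hf\rangle .$$
Thus $\|Hf\|^2\ge2\langle f,Hf\rangle$. As $H$ is positive semidefinite, each of its nonzero eigenvalues is at least $2$.

If $Hf=0$, then $f$ is constant on every fibre, and so it is invariant under switches. It is then constant, because the switch graph is connected.

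For completeness, here is the classical Havel–Hakimi argument for connectivity. Fix a vertex $k$ and a set $W$ of $d_k$ other vertices of largest degrees. If the neighbourhood $N(k)$ is not $W$, pick $i\in N(k)\setminus W$ and $j\in W\setminus N(k)$. Since $d_j\ge d_i$, some $l\notin\{i,j,k\}$ is adjacent to $j$ and not to $i$. Switching $ik,jl$ to $il,jk$ increases $|N(k)\cap W|$. So every graph can be brought to one with $N(k)=W$. Now delete $k$ and use induction.

Finally, $\langle f,f-f\circ\sigma_{ab}\rangle=D_{ab}+D_{ba}$. Summing over $\{a,b\}$ and using (5) again,
$$\langle f,\Delta f\rangle=\sum_{a\cap b=\emptyset}D_{ab}\ \ge\ \langle f,Hf\rangle\ \ge\ 2\operatorname{Var}f .$$
So the chain has spectral gap at least $2\theta\ge2/(3m^2)$, which gives the first mixing bound. The second follows from $m\le n^2/2$ and $|\Omega|\le2^{\binom n2}$. ∎

**Remark (bipartite graphs).** Given a bipartite graph with sides $U,W$, add all edges inside $U$. The new degrees satisfy $\sum_Ud_v-\sum_Wd_v=|U|(|U|-1)$. This forces $U$ to be a clique and $W$ to be independent in every realization. The two switch graphs are therefore isomorphic, so Theorem 1 also covers the bipartite results of [1].

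## 7. Proof of Theorem 2

Call a pair *internal* if it lies within one class. If $a$ is internal, moving within an $a$-fibre preserves the joint degree matrix. So $\Omega_c$ is a union of $a$-fibres, and it is preserved by every $\sigma_{ab}$.

Regard functions on $\Omega_c$ as functions on $\Omega$ that vanish elsewhere. The operator $H_c=\sum_{a\text{ internal}}h_a$ preserves this space, and Corollary 4, Lemma 6 and (5) apply unchanged. We need one more estimate, in which only internal pairs $b$ appear.

**Lemma 7.** *If $a$ is internal, then*
$$\sum_{b\text{ internal},\ b\cap a=\emptyset}(D_{ab}-Q_{ab})\ge-\tfrac23\|h_af\|^2 .$$

*Proof.* Work on one $a$-fibre with more than one point, in the notation of Section 4, and let $\varphi=h_af$. The two vertices of $a$ have equal degrees, so $s=2r$.

If $S$ lies within one class, Lemma 5 applies directly. Otherwise put $w_b=\mathbb E[\varphi\mid\chi_b=1]$ and $\rho_b=\mathbb P(\chi_b=1)\,w_b^2$. It suffices to show that the sum of $\rho_b$ over internal $b\subseteq S$ is at most $\frac23\|\varphi\|^2$.

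For each $k\in S$ we have $\sum_{b\ni k}\chi_b=r$, and hence $\sum_{b\ni k}w_b=0$. For $r=1$ this gives $w=0$, so let $r\ge2$.

Fix $b$. By these relations, the sum of $w_{b'}$ over pairs meeting $b$ in one point is $-2w_b$, and the sum over pairs disjoint from $b$ is $w_b$. Given $\chi_b=1$, the probability of $\chi_{b'}=1$ is $1/2$ for pairs of the first kind and $p=(r-1)/(2r-3)$ for pairs of the second kind. Hence
$$\mathbb E[K\varphi\mid\chi_b=1]=w_b-w_b+p\,w_b=p\,w_b .$$
This holds for every $\varphi$ of mean zero, so $K^2=pK$ on such functions. Therefore
$$\sum_{b\subseteq S}\rho_b=\langle\varphi,K\varphi\rangle\le p\,\|\varphi\|^2 .$$
If $r\ge3$, then $p\le2/3$ and we are done.

If $r=2$, then $p=1$ and $\mathbb P(\chi_b=1)=2/3$. By Cauchy–Schwarz,
$$\rho_b=\tfrac32\operatorname{Cov}(\varphi,\chi_b)^2\le\tfrac13\|\varphi\|^2 .$$
This suffices if $S$ contains at most two internal pairs. Otherwise the internal pairs form a triangle, and their complements are the other three pairs. Since $\chi_b=\chi_{S\setminus b}$, the triangle contributes half of the total, which is at most $\frac12\|\varphi\|^2$. ∎

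Expand $\|H_cf\|^2$ as in (1). Two overlapping internal pairs span a triple all of whose pairs are internal. So Corollary 4 and Lemmas 6 and 7 give
$$\|H_cf\|^2\ge\tfrac13\langle f,H_cf\rangle .$$
The switches $\sigma_{ab}$ with $a$ internal connect $\Omega_c$. This is due to Czabarka, Dutle, Erdős and Miklós [5], and a proof is included below. Hence the kernel of $H_c$ consists of the functions constant on $\Omega_c$, and its other eigenvalues are at least $1/3$.

Let $\Delta_c$ be the Laplacian of the switch graph induced on $\Omega_c$. For $f$ of mean zero on $\Omega_c$, inequality (5) gives
$$\langle f,\Delta_cf\rangle\ge\sum_{a\text{ internal}}\ \sum_{b:\,b\cap a=\emptyset}D_{ab}\ge\langle f,H_cf\rangle\ge\tfrac13\|f\|^2 .$$
The restricted chain has transition matrix $I-\theta\Delta_c$, so its spectral gap is at least $1/(9m^2)$. ∎

**Connectivity of $\Omega_c$** (following the balancing idea of [5]). We use Ryser's theorem [15]: any two $0/1$ matrices with the same row and column sums are connected by interchanges of $2\times2$ permutation submatrices.

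Let $n_\beta(v)$ be the number of neighbours of $v$ in $V_\beta$. Suppose that $\{i,j\}$ is internal, $n_\beta(i)>n_\beta(j)$ and $n_\gamma(i)<n_\gamma(j)$. Outside $\{i,j\}$, there are then $k\in V_\beta$ adjacent to $i$ but not $j$, and $l\in V_\gamma$ adjacent to $j$ but not $i$. Switching $ik,jl$ to $il,jk$ moves one unit of $n_\beta$ from $i$ to $j$, and one unit of $n_\gamma$ from $j$ to $i$. No other count changes.

If $n_\beta(i)\ge n_\beta(j)+2$, a suitable $\gamma$ exists because $d_i=d_j$, and the move decreases $\sum_{v,\beta}n_\beta(v)^2$. So from any graph we can reach one in which each $n_\beta$ varies by at most one on each class.

For such a graph and a class $V_\alpha$, take the array $(n_\beta(v))_{v\in V_\alpha,\,\beta}$ and subtract from each column the floor of its mean. The result is a $0/1$ matrix whose row and column sums do not depend on the graph. The moves above realize all its interchanges. By Ryser's theorem, any two graphs can thus be brought to have the same counts $n_\beta(v)$.

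To finish, connect the two graphs inside each class by the Havel–Hakimi argument, and between each two classes by Ryser's theorem. Every switch used has the form $\sigma_{ab}$ with $a$ internal. ∎
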